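\documentclass{amsart}
\usepackage{amssymb, amsmath}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cC}{\mathcal C}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}

\title[Totally real fields with regular lattices of given rank]{A finiteness theorem for totally real fields with regular quadratic lattices of given rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A definite quadratic lattice over a totally real number field is said to be regular if its values obey the local-global principle.
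We prove that, for each $m\ge 4$ and each degree $d=3$ or $d\ge 5$, only finitely many totally real fields of degree $d$ carry a regular lattice of rank $m$, and that the same holds for quartic fields without a quadratic subfield.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field with ring of integers $\fo$, and let $f$ be a totally positive definite quadratic form in $m$ variables over $\fo$.
For a totally positive $\alpha\in\fo$, an integral solution of
\begin{equation}\label{eqglobal}
f(x_1,\dots,x_m)=\alpha
\end{equation}
gives a solution of
\begin{equation}\label{eqlocal}
f(x_1,\dots,x_m)\equiv\alpha \pmod{\mathfrak n}
\end{equation}
for every nonzero ideal $\mathfrak n$.
The form is {\it regular} if, for all such $\alpha$, the congruences \eqref{eqlocal} are the only obstruction to \eqref{eqglobal}.
The notion goes back to Dickson \cite{D}.
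Over $\Q$, Watson \cite{W} proved that regular ternary forms fall into finitely many similarity classes, and Earnest \cite{E} showed that this fails in four variables.
Chan and Icaza \cite{CI} extended Watson's theorem to any fixed totally real field.

A different question is which fields carry a regular form of a given rank at all.
Two special classes of regular forms have been studied from this point of view.
Pfeuffer \cite{P} proved that forms of class number one and rank at least 3 exist over only finitely many totally real fields.
Universal forms, those representing all totally positive integers, exist over every such field by \cite{HKK}, but they may need many variables.
Kala and Yatsyna \cite{KY} showed that only finitely many fields of each degree have a universal ternary form, and Kala, Kominers, Oller and Yatsyna \cite{KKOY} removed the restriction on the degree.
For larger rank, Kala, Yatsyna and \.Zmija \cite{KYZ} proved that the real quadratic fields with a universal form of given rank have density zero, and Yatsyna \cite{Y} proved that the necessary rank is unbounded in every degree greater than 1.
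On the other hand, B.M. Kim \cite{K} found universal forms of rank 8 over infinitely many real quadratic fields.

For general regular forms of rank at least 4, the first results are due to Kala and Park \cite{KP}.
Assuming the generalized Riemann hypothesis and a conjecture on class numbers, they proved that the real quadratic fields with a regular form of given rank $m\ge4$ have density zero.
They left higher degrees open, pointing out that the counting method of \cite{KYZ} depends on continued fractions.

In this paper we settle the question in degree 3 and in every degree greater than 4.
We show, unconditionally, that for each such degree and each $m\ge 4$ the fields with a regular form of rank $m$ are {\it finite} in number.
The same is true of quartic fields without a quadratic subfield, and one may even allow a bounded number of exceptions to the local-global principle (Theorem \ref{thmmain}).
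By Kim's examples, no such theorem holds in degree 2.
Quartic fields with a quadratic subfield are not covered, and the proof gives no effective bound for the discriminant.

We begin, as in \cite{KP}, by using Watson transformations to obtain a form whose nonzero values are the totally positive elements of an ideal.
Nothing is known about the class of this ideal, so we forget its arithmetic and regard it as a lattice in $\R^d$, where $d=[F:\Q]$.
The main observation is that lattices arising from forms of bounded rank can approach a limit from one side only (Lemma \ref{lemlimit}).
This leaves them very few ways to degenerate.
The remaining cases are excluded by a version of the isolation argument of Cassels and Swinnerton-Dyer \cite{CSD}, which was developed further by Lindenstrauss and Weiss \cite{LW}.

We use the language of \cite{OM}.
An {\it $\fo$-lattice} $L$ is a finitely generated $\fo$-module, not necessarily free, which spans a totally positive definite quadratic space $(FL,Q)$ and satisfies $Q(L)\subseteq\fo$.
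The set of totally positive elements of $S\subseteq F$ is written $S^+$.
An element of $\fo^+$ is {\it locally represented} by $L$ if it lies in $Q(L_\fp)$ for every prime ideal $\fp$.
It is an {\it exception} of $L$ if, in addition, it does not lie in $Q(L)$.
We write $\ex(L)$ for the number of exceptions modulo squares of units, so that $L$ is regular exactly when $\ex(L)=0$.

To avoid confusion, a discrete subgroup of rank $d$ in $\R^d$ will be called a {\it point lattice}.
Its dual is denoted by $\Lambda^*$, and $\Lambda_k\to\Lambda$ means that $\Lambda_k=g_k\Lambda$ for some matrices $g_k\to I$.
We put $\cC=(0,\infty)^d$.
The group of diagonal matrices with positive diagonal entries is denoted by $D$, and its subgroup of determinant 1 by $A$.
For $B\subseteq\{1,\dots,d\}$, we write $B^c$ for the complement, $\R^B$ for the coordinate subspace, $\pi_B$ for the projection onto $\R^B$, and $A_B$ for the group of elements of $A$ acting trivially on $\R^{B^c}$.
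A nonempty set $B$ is {\it rational for $\Lambda$} if $\pi_B(\Lambda)$ is discrete.
This holds if and only if $\Lambda\cap\R^{B^c}$ spans $\R^{B^c}$, and if and only if $\Lambda^*\cap\R^B$ spans $\R^B$.

Two facts from the geometry of numbers will be used (see \cite{C1} and \cite[Chapter 12]{C2}).
The first is Mahler's criterion: a set of point lattices of fixed covolume is relatively compact if and only if their nonzero vectors stay away from $0$.
The second is that, for a positive definite real quadratic form $T$, the group $\Z^n$ has a basis $b_1,\dots,b_n$ with $T(b_1)\le\dots\le T(b_n)$ and
\begin{equation}\label{eqreduced}
T\Bigl(\sum_j x_jb_j\Bigr)\ge c_n\sum_j x_j^2\,T(b_j)\qquad(x_j\in\R),
\end{equation}
where $c_n>0$ depends only on $n$.
We call such a basis {\it reduced}.

\section{Value sets of regular lattices and their limits}

The first lemma is essentially \cite[Theorem 1.1]{KP}, and the transformations in its proof are those of \cite{W} and \cite{CI}.
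We include a short proof of the version we need.

\begin{lem}\label{lemideal}
Let $L$ be an $\fo$-lattice of rank at least $4$.
There is a nonzero ideal $\fa\subseteq\fo$ such that $L'=\{v\in L: Q(v)\in\fa\}$ is a sublattice of $L$ and every element of $\fa^+$ is locally represented by $L$.
\end{lem}

\begin{proof}
Fix a prime $\fp$ with uniformizer $\varpi$, and put $M_t=\{v\in L_\fp: Q(v)\in\varpi^t\fo_\fp\}$ for $t\ge0$.
We claim that, for some $t$, the set $M_t$ is an $\fo_\fp$-module and $Q(M_t)=\varpi^t\fo_\fp$.

Suppose that $M_t$ is a module, as is the case for $t=0$.
Then $q=\varpi^{-t}Q$ and $b(x,y)=q(x+y)-q(x)-q(y)$ are integral on $M_t$.
If $b(x,y)$ is a unit for some $x\in M_{t+1}$ and $y\in M_t$, then
$$
q(y+cx)=q(y)+c\,b(x,y)+c^2q(x)\qquad(c\in\fo_\fp)
$$
takes every value in $\fo_\fp$ by Hensel's lemma, and the claim holds.
If there is no such pair, then $M_{t+1}$ is closed under addition and hence is a module.

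We may therefore assume that all $M_t$ are modules.
Then $F_\fp L_\fp$ is anisotropic.
Otherwise $L_\fp$ would contain isotropic vectors $x,y$ with $Q(x+y)\neq0$, although $x+y\in M_t$ for all $t$.
Consequently, for large $t$, every vector of $F_\fp L_\fp$ with value in $\varpi^t\fo_\fp$ belongs to $L_\fp$.
A nondegenerate space of dimension at least 4 over $F_\fp$ is universal, so the claim follows.

Let $t_\fp$ be an exponent as in the claim.
For almost all $\fp$ we can take $t_\fp=0$ by \cite[92:1b]{OM}.
The ideal $\fa=\prod\fp^{t_\fp}$ has the required properties.
\end{proof}

We call a point lattice $\Lambda\subset\R^d$ {\it $N$-representable} if there is a $d$-tuple $\mathbf Q=(Q_1,\dots,Q_d)$ of positive semidefinite real quadratic forms in $N$ variables such that
\begin{equation}\label{eqrep}
\Lambda\cap\cC\subseteq\mathbf Q(\Z^N)\subseteq\Lambda .
\end{equation}
This property is preserved by the action of $D$, and it persists when $N$ is increased.
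The second inclusion means that $\mathbf Q(x)=\sum_{i\le j}x_ix_j\gamma_{ij}$ with coefficients $\gamma_{ij}\in\Lambda$.

Let $\sigma=(\sigma_1,\dots,\sigma_d):F\to\R^d$ be given by the embeddings of $F$.

\begin{lem}\label{lemreg}
Let $L$ be an $\fo$-lattice of rank $m\ge4$ with $\ex(L)\le t$.
Then $\sigma(\fa)$ is $d(m+t)$-representable for some nonzero ideal $\fa$.
\end{lem}

\begin{proof}
Take $\fa$ and $L'$ from Lemma \ref{lemideal}.
Let $\alpha_1,\dots,\alpha_s$, with $s\le t$, represent the exceptions of $L$ in $\fa$ modulo squares of units.
Every element of $\fa^+$ which is not an exception is a value of $L$, hence of $L'$.
Thus the set of values of $L'\perp\langle\alpha_1,\dots,\alpha_s\rangle$ is $\fa^+\cup\{0\}$.
This lattice is a free $\Z$-module of rank at most $d(m+t)$, and we take for $\mathbf Q$ its quadratic map followed by $\sigma$.
\end{proof}

The next two lemmas contain everything that we will use about representability.

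\begin{lem}\label{lemlimit}
Let $\Lambda$ be a point lattice and let $g_k\to I$.
If every $g_k\Lambda$ is $N$-representable, then
\begin{enumerate}[(i)]
\item $\Lambda$ is $N$-representable;
\item all entries of $g_k$ are nonnegative when $k$ is large.
\end{enumerate}
\end{lem}

\begin{proof}
The hypothesis is inherited by every subsequence, so it is enough to prove (ii) along some subsequence.
Let $\mathbf Q_k$ satisfy \eqref{eqrep} for $g_k\Lambda$, and let $T_k$ be the sum of its components.
These are semidefinite, so the null space of $T_k$ is their common radical.
This is a rational subspace, because the coefficients of $\mathbf Q_k$ lie in a point lattice.
After factoring it out and passing to a subsequence, we may assume that each $T_k$ is positive definite on $\Z^n$, where $n\le N$ is fixed.
We may also assume that the standard basis $e_1,\dots,e_n$ is reduced for each $T_k$, and that $T_k(e_j)$ is bounded for $j\le r$ and tends to infinity for $j>r$.

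The restriction of $g_k^{-1}\mathbf Q_k$ to $\Z^r=\Z e_1+\dots+\Z e_r$ has bounded coefficients, and they lie in $\Lambda$.
Along a further subsequence it is therefore a fixed map $\mathbf Q:\Z^r\to\Lambda$.
The components of $\mathbf Q=\lim\mathbf Q_k|_{\Z^r}$ are positive semidefinite.

Let $\alpha\in\Lambda\cap\cC$.
For large $k$ we have $g_k\alpha\in\cC$, and so $g_k\alpha=\mathbf Q_k(x_k)$ for some $x_k\in\Z^n$.
Since $T_k(x_k)$ is bounded, \eqref{eqreduced} shows that $x_k\in\Z^r$ for large $k$.
Hence $\alpha\in\mathbf Q(\Z^r)$, which proves (i).

Now fix any $k$ in the subsequence.
We have just seen that
$$
g_k(\Lambda\cap\cC)\subseteq g_k\mathbf Q(\Z^r)=\mathbf Q_k(\Z^r)\subseteq\overline{\cC}.
$$
The rays through points of $\Lambda\cap\cC$ are dense in $\overline\cC$.
Therefore $g_k\overline\cC\subseteq\overline\cC$, and this is (ii).
\end{proof}

\begin{lem}\label{lemcount}
The set of $h\in\mathrm{GL}_d(\R)$ for which $h\Z^d$ is $N$-representable is a countable union of cosets $Dh$.
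\end{lem}

\begin{proof}
If $\mathbf Q$ satisfies \eqref{eqrep} for $h\Z^d$, then $h^{-1}\mathbf Q$ is a $d$-tuple of forms with integer coefficients, and there are only countably many such tuples.
The tuple determines $h^{-1}\overline\cC$, which is the closed cone generated by its values.
If $h^{-1}\overline\cC=h_1^{-1}\overline\cC$, then $h_1h^{-1}$ permutes the edges of $\overline\cC$, so it is an element of $D$ times a permutation matrix.
\end{proof}

\section{Degenerations of representable point lattices}

Consider an arbitrary sequence of point lattices $\Lambda_k\subset\R^d$.
Choose a basis $b_{1,k},\dots,b_{d,k}$ of $\Lambda_k$ which is reduced for the Euclidean form, and put $\lambda_{j,k}=|b_{j,k}|$.
Let $M_k$ be the matrix with columns $b_{j,k}/\lambda_{j,k}$.
We call the sequence {\it standard} if $M_k$ converges to a matrix $M$ and each ratio $\lambda_{j+1,k}/\lambda_{j,k}$ converges in $[1,\infty]$.
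Every sequence has a standard subsequence.
By \eqref{eqreduced}, the matrix $M$ is invertible, and $\lambda_{1,k}\cdots\lambda_{d,k}$ is comparable to the covolume of $\Lambda_k$.

An index $r$ with $1\le r<d$ is a {\it gap} of a standard sequence if $\lambda_{r+1,k}/\lambda_{r,k}\to\infty$.
If the covolume is constant and $\lambda_{1,k}\to0$, there is at least one gap.
Let $P_{r,k}$ and $P_r$ be the spans of the first $r$ columns of $M_k$ and $M$, respectively, so that $P_{r,k}\to P_r$.
Again by \eqref{eqreduced},
\begin{equation}\label{eqoutside}
|v|\ge\sqrt{c_d}\,\lambda_{r+1,k}\qquad\text{for all }v\in\Lambda_k\setminus P_{r,k}.
\end{equation}

A numbering of the coordinates of $\R^d$ is {\it admissible} if all leading principal minors of $M$ are nonzero.
Equivalently, the first $\nu$ coordinates define an isomorphism $P_\nu\to\R^\nu$ for every $\nu$.
Such a numbering can be built one step at a time.
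Once $\nu-1$ coordinates have been chosen, their common kernel in $P_\nu$ is a line, and any coordinate which does not vanish on this line may come next.

The following lemma is a form of Margulis's observation that a fixed compact set meets every $A$-orbit of point lattices of covolume one (see the appendix to \cite{TW}).

\begin{lem}\label{lemrescale}
Let $\Lambda_k$ be a standard sequence, number the coordinates admissibly, and put $\Delta_k=\diag(\lambda_{1,k},\dots,\lambda_{d,k})$.
Along a subsequence we have $\Delta_k^{-1}\Lambda_k=h_k\Z^d$ with $h_k\to h\in\mathrm{GL}_d(\R)$, and for every gap $r$ the following hold.
\begin{enumerate}[(i)]
\item The first $r$ columns of $h_k$ span $\Delta_k^{-1}P_{r,k}$.
\item The first $r$ columns of $h$ span $\R^{\{1,\dots,r\}}$. In particular, $\{r+1,\dots,d\}$ is rational for $h\Z^d$.
\end{enumerate}
\end{lem}

\begin{proof}
For large $k$ we can write $M_k=S_kV_k$, where $V_k$ is upper triangular unipotent, and $S_k$ is lower triangular and converges to an invertible matrix.
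Then
$$
\Delta_k^{-1}\Lambda_k=(\Delta_k^{-1}S_k\Delta_k)(\Delta_k^{-1}V_k\Delta_k)\Z^d .
$$
The $(i,j)$ entry of the first factor is $(S_k)_{ij}\lambda_{j,k}/\lambda_{i,k}$.
So this factor converges to an invertible lower triangular matrix, whose $(i,j)$ entry is zero whenever $j\le r<i$ for a gap $r$.
By integral column operations, the second factor can be written as $V_k'\gamma_k$, where both matrices are upper triangular unipotent, $\gamma_k$ is integral and $V'_k$ is bounded.
Pass to a subsequence on which $V'_k$ converges, and put $h_k=\Delta_k^{-1}S_k\Delta_kV_k'$.
Then (ii) is clear, and (i) follows from $h_k=\Delta_k^{-1}M_k\Delta_k\gamma_k^{-1}$.
\end{proof}

For representable lattices, each admissible numbering imposes a sign condition through Lemma \ref{lemlimit}.
Taken together, these conditions are very restrictive.

\begin{lem}\label{lemflag}
If $r$ is a gap of a standard sequence of $N$-representable point lattices, then $P_r$ has a basis consisting of vectors with pairwise disjoint supports.
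\end{lem}

\begin{proof}
Call a nonzero vector $y\in P_r$ {\it elementary} if every vector of $P_r$ which vanishes wherever $y$ does is a multiple of $y$.
We first show, by induction over the gaps, that the nonzero coordinates of an elementary vector $y$ all have the same sign.
Let $r'$ be the preceding gap, or $0$ if there is none.
If $y\in P_{r'}$, then $y$ is elementary in $P_{r'}$ and the induction hypothesis applies.

Suppose that $y\notin P_{r'}$.
Choose a set $B_0$ of $r-1$ coordinates whose common kernel in $P_r$ is $\R y$.
Choose a coordinate $j$ with $y_j\ne0$, and put $B=B_0\cup\{j\}$.
Then $\pi_{B_0}$ is injective on $P_{r'}$ and $\pi_B$ is injective on $P_r$.
Hence there is an admissible numbering whose first $r'$ coordinates lie in $B_0$ and whose first $r$ coordinates form $B$.
In this numbering $r'<j\le r$, so $\lambda_{i,k}/\lambda_{j,k}$ is bounded for every $i\le r$.

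Apply Lemma \ref{lemrescale} and put $g_k=h_kh^{-1}$.
Then $g_k\to I$, and $g_k(h\Z^d)=\Delta_k^{-1}\Lambda_k$ is $N$-representable.
By Lemma \ref{lemlimit}(ii), the vector
$$
z_k=\lambda_{j,k}^{-1}\,\Delta_k\,g_k\,e_j
$$
has nonnegative coordinates for large $k$.
It lies in $P_{r,k}$ by Lemma \ref{lemrescale}.
For $i\le r$, its $i$-th coordinate $(\lambda_{i,k}/\lambda_{j,k})(g_k)_{ij}$ tends to $1$ if $i=j$ and to $0$ otherwise.
Since $P_{r,k}\to P_r$ and $\pi_B$ is injective on $P_r$, we get $z_k\to y/y_j$.
This proves the assertion on signs.

Now choose any $B$ for which $\pi_B:P_r\to\R^B$ is bijective.
For $j\in B$, let $y^{(j)}\in P_r$ be the vector projecting to $e_j$.
These vectors form a basis of $P_r$.
They are elementary, and hence nonnegative.
Suppose that $y^{(i)}$ and $y^{(j)}$, with $i\ne j$, are both positive at a coordinate $l$.
Then
$$
y^{(j)}_l\,y^{(i)}-y^{(i)}_l\,y^{(j)}
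$$
spans the space of vectors of $P_r$ vanishing on $(B\setminus\{i,j\})\cup\{l\}$, so it is elementary.
But its $i$-th and $j$-th coordinates have opposite signs.
Thus the supports are pairwise disjoint.
\end{proof}

A point lattice is {\it arithmetic} if it has the form $a\sigma(\fa)$, where $a\in D$ and $\fa$ is a free $\Z$-module of rank $d$ in a totally real field $F$ of degree $d$.
The dual of such a lattice is again arithmetic, so no nonzero vector of the dual has a zero coordinate.
The field $F$ is isomorphic to the algebra of diagonal matrices preserving the $\Q$-span of the lattice, so it depends only on the $D$-orbit.

\begin{lem}\label{lemhalf}
Let $\Lambda$ be a limit of arithmetic $N$-representable point lattices.
If $B$ is rational for $\Lambda$, then $|B|\ge d/2$.
\end{lem}

\begin{proof}
Write the approximating lattices as $g_k\Lambda$ with $g_k\to I$.
We may assume that $s=|B|<d$, and we put $r=d-s$.
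Let $w_1,\dots,w_s$ be a basis of $\Lambda^*\cap\R^B$.
The vectors $g_k^{-\mathsf T}w_j$ lie in $(g_k\Lambda)^*$, so they have no zero coordinate.
For $i\notin B$, the numbers
$$
\delta_{i,k}=\max_{1\le j\le s}\bigl|(g_k^{-\mathsf T}w_j)_i\bigr|
$$
are therefore positive, and they tend to $0$.
Let $a_k\in D$ have $i$-th entry $1$ for $i\in B$ and $\delta_{i,k}$ for $i\notin B$.
Put
$$
\Lambda_k=a_kg_k\Lambda,\qquad w_{j,k}=a_k^{-1}g_k^{-\mathsf T}w_j\in\Lambda_k^* .
$$
The $w_{j,k}$ are bounded and $\pi_B(w_{j,k})\to w_j$.
After passing to a subsequence, we may assume that $\Lambda_k$ is standard and that $w_{1,k},\dots,w_{s,k}$ converge.
Their limits span a subspace $W$ of dimension $s$.
By the choice of $\delta_{i,k}$, no coordinate vanishes identically on $W$.

Let $x\in\Lambda\cap\R^{B^c}$.
The coordinates of $a_kg_kx$ outside $B$ tend to $0$.
This vector is orthogonal to all $w_{j,k}$, so its coordinates in $B$ tend to $0$ as well.
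Thus $\Lambda_k$ contains $r$ independent vectors tending to $0$, and $\lambda_{r,k}\to0$ by \eqref{eqoutside}.
On the other hand, a vector of $\Lambda_k$ which is not orthogonal to some $w_{j,k}$ has a nonzero integral inner product with it, so its length is bounded away from $0$.
It follows that $P_{r,k}$ is the orthogonal complement of $w_{1,k},\dots,w_{s,k}$ for large $k$, that $r$ is a gap, and that $W=P_r^\perp$.

By Lemma \ref{lemflag}, the space $P_r^\perp$ is spanned by vectors with at most two nonzero coordinates.
So $W$ has a basis of $s$ such vectors.
Their supports cover all $d$ coordinates, whence $d\le2s$.
\end{proof}

\section{Totally real fields with regular lattices of given rank}

Fix $d\ge3$ and $N$.
Until the end of Proposition \ref{propfinite}, we suppose that $\Lambda_1,\Lambda_2,\dots$ is an infinite sequence of arithmetic $N$-representable point lattices of covolume one, lying in distinct $A$-orbits.
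Put
$$
Y=\bigcap_{n\ge1}\overline{\bigcup_{k\ge n}A\Lambda_k}.
$$
This is a closed $A$-invariant set of point lattices of covolume one.
Its members are $N$-representable by Lemma \ref{lemlimit}(i), and Lemma \ref{lemhalf} applies to each of them.
When Lemma \ref{lemrescale} is applied to a sequence of constant covolume, $\det\Delta_k$ has a positive limit, so the rescaling matrices may be normalized to have determinant one.
In particular, $Y$ is nonempty.

\begin{lem}\label{lemunits}
Let $B_0$ be rational for $\Lambda\in Y$.
There are a point lattice $\Lambda'\in\overline{A_{B_0}\Lambda}$ and a set $B\subseteq B_0$ such that
\begin{enumerate}[(i)]
\item $B$ is rational for $\Lambda'$, but no proper subset of $B$ is;
\item $U=\{u\in A_B: u\Lambda'=\Lambda'\}$ is a discrete cocompact subgroup of $A_B$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $Z=\overline{A_{B_0}\Lambda}\subseteq Y$.
Let $B$ be a subset of $B_0$ of least size which is rational for some $\Lambda_0\in Z$.
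Put $\Gamma=\Lambda_0\cap\R^{B^c}$ and $\Omega=\pi_B(\Lambda_0)$.
For $a\in A_B$, the lattice $a\Lambda_0$ meets $\R^{B^c}$ in $\Gamma$ and projects onto $a\Omega$.
By Mahler's criterion, a family of lattices $a\Lambda_0$ is thus relatively compact whenever the corresponding family $a\Omega$ is.

Suppose that $A_B\Omega$ is not relatively compact.
Then it contains a standard sequence with a gap.
Lemma \ref{lemrescale}, applied in $\R^B$, gives $a_k\in A_B$ such that $a_k\Omega\to\Omega'$ and some proper subset $B'$ of $B$ is rational for $\Omega'$.
A subsequence of $a_k\Lambda_0$ converges to a member of $Z$ whose projection to $\R^B$ is contained in $\Omega'$.
Then $B'$ is rational for this member, contrary to the choice of $B$.

Hence $\overline{A_B\Lambda_0}$ is compact, and it contains a minimal nonempty closed $A_B$-invariant subset $Z_0$.
Every member of $Z_0$ contains $\Gamma$, and so satisfies (i) by the choice of $B$.
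By Lemma \ref{lemcount}, $Z_0$ is covered by countably many sets $K\Lambda'$ with $K\subset A$ compact and $\Lambda'\in Z_0$.
By Baire's theorem, one of them contains a nonempty open subset of $Z_0$.
Since $Z_0$ is minimal and compact, finitely many $A_B$-translates of this open set cover $Z_0$.
After enlarging $K$, we therefore have $A_B\Lambda'\subseteq K\Lambda'$.

So each $a\in A_B$ can be written as $a=\kappa\gamma$, where $\kappa\in K$ and $\gamma\in A$ stabilizes $\Lambda'$.
The restriction of $\gamma$ to $\R^{B^c}$ equals that of $\kappa^{-1}$.
It is a bounded automorphism of the lattice $\Lambda'\cap\R^{B^c}$, so only finitely many restrictions occur.
Let $\gamma_1,\dots,\gamma_n\in A$ be elements stabilizing $\Lambda'$ which realize them.
Then $\gamma_i^{-1}\gamma\in U$ for some $i$, and hence
$$
A_B=\Bigl(A_B\cap\bigcup_{i}K\gamma_i\Bigr)U.
$$
Thus $U$ is cocompact.
It is discrete because it stabilizes a point lattice.
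\end{proof}

The next lemma is the isolation step, modelled on \cite{CSD} and \cite{LW}.

\begin{lem}\label{lemisolation}
In the situation of Lemma \ref{lemunits}, we have $|B|=2$, and $B^c$ is rational for $\Lambda'$.
\end{lem}

\begin{proof}
Put $s=|B|$.
Lemma \ref{lemhalf} gives $s\ge2$.
Suppose that $s\ge3$.
The logarithm identifies $A_B$ with the Euclidean space
$$
H=\Bigl\{x\in\R^B:\sum_i x_i=0\Bigr\}\subset\R^d,
$$
and $\log U$ is a lattice of rank $s-1$ in $H$.
Let $J$ be the set of pairs $(i,j)$ with $i\neq j$ and $\{i,j\}\cap B\ne\emptyset$.
To such a pair we attach the linear form $x_i-x_j$ on $H$.
The resulting set $\Phi$ consists of the forms
$$
x_i-x_j,\qquad x_i,\qquad -x_i\qquad(i,j\in B,\ i\ne j).
$$
As $s\ge 3$, these forms are nonzero on $H$ and no two of them are positively proportional.

We claim that $\varphi(\log U)$ is dense in $\R$ for every $\varphi\in\Phi$.
Let $F_0$ be the $\Q$-algebra of endomorphisms of $\Q\,\pi_B(\Lambda')$ generated by $U$.
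It consists of diagonal matrices on $\R^B$.
It has dimension $s$, because some element of $U$ has $s$ distinct entries on $B$.
The support of a nonzero singular element of $F_0$ would be a proper subset of $B$ rational for $\Lambda'$.
Hence $F_0$ is a totally real field of degree $s$, its embeddings are given by the entries indexed by $B$, and $U$ is a group of units of $F_0$.
If $\varphi=\pm x_i$, then $\varphi$ is injective on $\log U$, and the image has rank $s-1\ge2$.
If $\varphi=x_i-x_j$, then the kernel of $\varphi$ on $\log U$ comes from units of a proper subfield.
This kernel has rank at most $s/2-1$, so the image has rank at least $s/2>1$.
A subgroup of $\R$ of rank at least 2 is dense, which proves the claim.

Since $\Lambda'\in Y$, there are $g_k\to I$ such that the lattices $g_k\Lambda'$ are arithmetic, $N$-representable and in distinct $D$-orbits.
Multiplying on the left by elements of $D$, we may assume that all diagonal entries of $g_k$ are $1$.
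For $\varphi\in\Phi$, let $\varepsilon_{\varphi,k}$ be the maximum of $|(g_k)_{ij}|$ over the pairs in $J$ with form $\varphi$.
For large $k$ these numbers are not all zero.
Indeed, if they were and $s=d$, we would have $g_k=I$, which can happen only once.
If they were and $s<d$, the set $B$ would be rational for $g_k\Lambda'$, which is impossible for an arithmetic lattice.
Therefore
$$
R_k=\min_{\varphi\in\Phi}\frac{-\log\varepsilon_{\varphi,k}}{\|\varphi\|}
$$
is finite for large $k$, and it tends to infinity.
We may assume that the minimum is always attained at the same form $\varphi_0$.

Let $\xi\in H$ be the unit vector with $\varphi_0(\xi)=\|\varphi_0\|$.
For $\varphi\ne\varphi_0$ we have $\varphi(\xi)<\|\varphi\|$, so that
\begin{equation}\label{eqamplify}
\varepsilon_{\varphi_0,k}\,e^{\varphi_0(R_k\xi)}=1,\qquad
\varepsilon_{\varphi,k}\,e^{\varphi(R_k\xi)}\le e^{-R_k(\|\varphi\|-\varphi(\xi))}\longrightarrow0 .
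\end{equation}
Choose $u_k\in U$ with $\log u_k-R_k\xi$ bounded.
Conjugation by $u_k$ multiplies an entry with form $\varphi$ by $e^{\varphi(\log u_k)}$, and it does not change the entries outside $J$.
By \eqref{eqamplify}, along a subsequence,
$$
u_kg_ku_k^{-1}\longrightarrow I+E,
$$
where $E\ne0$ is supported on the pairs with form $\varphi_0$.
These pairs are off the diagonal and lie in a single row or column, so $E^2=0$.

For any $u\in U$, the $N$-representable lattices
$$
uu_kg_k\Lambda'=(uu_k)g_k(uu_k)^{-1}\Lambda'
$$
converge to $(I+\tau E)\Lambda'$, where $\tau=e^{\varphi_0(\log u)}$.
By the claim and Lemma \ref{lemlimit}(i), the lattice $(I+\tau E)\Lambda'$ is $N$-representable for every $\tau>0$.
But $(I+\tau E)(I+\tau'E)^{-1}=I+(\tau-\tau')E$ is not diagonal when $\tau\ne\tau'$.
This contradicts Lemma \ref{lemcount}, and so $s=2$.

Finally, let $u\in U$ be different from $I$.
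Its fixed space is exactly $\R^{B^c}$.
Since $u$ is an automorphism of $\Lambda'^*$, this space is spanned by vectors of $\Lambda'^*$.
Hence $B^c$ is rational for $\Lambda'$.
\end{proof}

\begin{prop}\label{propfinite}
A sequence $\Lambda_1,\Lambda_2,\dots$ as above can exist only if $d=4$.
In that case, the field of $\Lambda_k$ has a quadratic subfield for all but finitely many $k$.
\end{prop}

\begin{proof}
Apply Lemmas \ref{lemunits} and \ref{lemisolation} to any member of $Y$, with $B_0=\{1,\dots,d\}$.
We obtain $\Lambda'\in Y$ with rational sets $B$ and $B^c$ of sizes $2$ and $d-2$.
By Lemma \ref{lemhalf}, both sizes are at least $d/2$.
Hence $d=4$.

We next show that every rational set for a member $\Lambda$ of $Y$ has even size.
Size 1 is excluded by Lemma \ref{lemhalf}.
Suppose that, say, $B_0=\{1,2,3\}$ is rational for $\Lambda$.
Then $\Lambda$ contains a nonzero vector $v$ on the fourth axis, and so does every member of $\overline{A_{B_0}\Lambda}$.
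By Lemmas \ref{lemunits} and \ref{lemisolation}, one such member $\Lambda''$ has a rational set of the form $\{j,4\}$.
The plane lattice $\pi_{\{j,4\}}(\Lambda'')$ contains $v$, so $\{j\}$ is rational for $\Lambda''$, which is impossible.
By Lemma \ref{lemrescale}(ii), it follows that
\begin{equation}\label{eqgap}
\text{a standard sequence in }A\Lambda_{n_k},\ n_k\to\infty,\text{ has no gap other than }2 .
\end{equation}

Suppose now that the last assertion of the proposition is false.
Replacing the original sequence by a subsequence, we may assume from the outset that none of the fields has a quadratic subfield.
Take $g_k\to I$ with $g_k\Lambda'\in A\Lambda_{n_k}$ and $n_k\to\infty$.
Let $v,w$ be a basis of $\Gamma=\Lambda'\cap\R^{B^c}$, and let $p_{ij}$ be the $2\times2$ minors of the matrix with columns $g_kv,g_kw$.
Up to a common factor in $D$, these two columns are $\sigma(\alpha)$ and $\sigma(\beta)$ with $\alpha/\beta\notin\Q$.
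The element $\alpha/\beta$ generates its quartic field, so its conjugates are distinct and all $p_{ij}$ are nonzero.
As $k\to\infty$, the minors stay bounded and all but one of them tend to $0$.
Hence
$$
\mu_k=\max\{|p_{12}p_{34}|,\ |p_{13}p_{24}|,\ |p_{23}p_{14}|\}
$$
is positive and tends to $0$.

Choose $a_k\in A$ so that the minors of $a_kg_kv,\,a_kg_kw$ with indices $12$, $13$ and $23$ all have absolute value $\sqrt{\mu_k}$.
The products defining $\mu_k$ are invariant under $A$, so the other three minors have absolute value at most $\sqrt{\mu_k}$.
Thus the rank two lattice $a_kg_k\Gamma$ has covolume at most $\sqrt{6\mu_k}$ in its span.

Pass to a standard subsequence of $a_kg_k\Lambda'$.
These lattices have covolume one and contain nonzero vectors tending to $0$.
By \eqref{eqgap}, the index $2$ is a gap and there is no other.
So $\lambda_{1,k}\asymp\lambda_{2,k}$ and $\lambda_{3,k}\asymp\lambda_{4,k}$, which gives $\lambda_{1,k}\lambda_{3,k}\asymp1$.
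Applying \eqref{eqoutside} to a reduced basis, we see that a sublattice of rank two not contained in $P_{2,k}$ has covolume $\gg\lambda_{1,k}\lambda_{3,k}\gg1$.
Therefore $a_kg_k\Gamma$ spans $P_{2,k}$ for large $k$.
It follows that the Pl\"ucker coordinates of $P_2$ with indices $12$, $13$ and $23$ are all nonzero.

By Lemma \ref{lemflag}, however, $P_2$ is spanned by two vectors with disjoint supports.
Its Pl\"ucker coordinate with index $ij$ is nonzero only if $i$ lies in one support and $j$ in the other.
This cannot hold for all three of the pairs $12$, $13$, $23$, and the proof is complete.
\end{proof}

We can now return to quadratic lattices.

\begin{thm}\label{thmmain}
Let $m\ge4$ and $t\ge0$ be integers.
\begin{enumerate}[(i)]
\item If $d=3$ or $d\ge5$, then only finitely many totally real fields of degree $d$ admit an $\fo$-lattice $L$ of rank $m$ with $\ex(L)\le t$.
\item The same holds for totally real quartic fields without a quadratic subfield.
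\end{enumerate}
In particular, in each of these cases only finitely many fields admit a regular lattice of rank $m$.
\end{thm}

\begin{proof}
Put $N=d(m+t)$.
By Lemma \ref{lemreg} and a rescaling, each field in question gives an arithmetic $N$-representable point lattice of covolume one.
Nonisomorphic fields give distinct $A$-orbits.
Infinitely many fields would thus contradict Proposition \ref{propfinite}.
\end{proof}

\begin{rmk}
Let $\rho(F)$ be the least rank $m\ge4$ of a regular lattice over $F$, which is finite by \cite{HKK}.
The theorem says that $\rho(F)$ tends to infinity with the discriminant of $F$ in each of the families (i) and (ii).
It also applies to $n$-regular lattices of rank $m\ge\max(n,4)$, that is, to lattices which represent every lattice of rank $n$ represented by their genus.
Such a lattice is regular, because each locally represented element is a value of a sublattice of rank $n$ of some lattice in the genus.
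\end{rmk}

We end by showing what happens in degree 2.

\begin{exam}
Let $n^2-1$ be squarefree, $F=\Q(\sqrt{n^2-1})$ and $\epsilon=n+\sqrt{n^2-1}$.
Then $\fo=\Z\epsilon+\Z$, and $F$ has a universal form of rank 8 by \cite{K}.
Hence the arithmetic point lattices
$$
\begin{pmatrix}\epsilon^{-1}&0\\0&1\end{pmatrix}\sigma(\fo)=\begin{pmatrix}1&\epsilon^{-1}\\ \epsilon^{-1}&1\end{pmatrix}\Z^2
$$
are all $16$-representable.
They converge to $\Z^2$ through matrices with nonnegative entries, in accordance with Lemma \ref{lemlimit}.
The limit has rational sets of size 1, which Lemma \ref{lemhalf} allows for $d=2$ but for no larger $d$.
\end{exam}

\end{document}
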